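# Proper Coloring in the Planted Model Down to the Kesten–Stigum Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the problem of finding a proper $k$-coloring of a sparse random graph with a planted coloring. Krzakala and Zdeborová predicted in 2009 that the problem becomes easy once the average degree $d$ exceeds the Kesten–Stigum threshold $(k-1)^2$. The known algorithms, which go back to Alon and Kahale, require $d$ to exceed a large unspecified constant. We prove the prediction for every $k\ge 21$: for each fixed $d>(k-1)^2$, a polynomial-time algorithm finds a proper $k$-coloring with high probability. The algorithm also describes all proper $k$-colorings, so they can be counted exactly and sampled exactly uniformly. For $3\le k\le 20$, the same conclusions hold when $d\ge 20(k-1)$. The main step is a one-dimensional inequality showing that belief propagation amplifies arbitrarily weak symmetric information about the colors until the error probability is exponentially small in $d/k$.

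## 1 Introduction

Coloring a $k$-colorable graph with $k\ge3$ colors is NP-hard, which has led to a long line of work on random instances. The standard way to generate such an instance is to plant a solution. One assigns a random color to each of $n$ vertices and then inserts edges at random between vertices of different colors, so that the average degree is $d$. The goal is to find a proper $k$-coloring from the graph alone. When $d$ is constant, the planted coloring itself cannot be recovered, since a constant fraction of the vertices are isolated. Any proper coloring therefore counts as a solution.

Alon and Kahale (1997) showed that the problem can be solved in polynomial time when $d$ is a sufficiently large constant. Using the cavity method and numerical experiments, Krzakala and Zdeborová (2009) predicted that the transition from hard to easy instances occurs exactly at
$$d=(k-1)^2,$$
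the Kesten–Stigum (KS) threshold of the model. It is now known that a partition *correlated* with the planted coloring can be found above this threshold. However, such a partition may be only slightly better than a random guess, whereas a proper coloring must satisfy every edge. This raises the question of whether the constraint satisfaction problem itself can be solved throughout the predicted range. We show that it can for all $k\ge21$.

### 1.1 Related Works

Dense planted instances were solved by Kučera (1977) and Dyer and Frieze (1989); see Marcussen et al. (2026) for recent results on their average complexity. Blum and Spencer (1995) treated degrees as small as $n^{\varepsilon}$. Alon and Kahale (1997) reached constant degree by combining a spectral approximation with recoloring, uncoloring, and exhaustive search. Later, Ben-Shimon and Vilenchik (2007) interpreted their refinement as message passing. Coja-Oghlan et al. (2010) treated uniformly random $k$-colorable graphs of large constant degree and showed that their colorings form a single cluster. Coja-Oghlan (2007) handled semirandom graphs of logarithmic degree, while David and Feige (2016) and Wrzos-Kaminska (2026) studied colorings planted in expanders. To our knowledge, all previous guarantees for finding a proper coloring in this regime require the degree to be at least a sufficiently large constant.

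Planted coloring is also a stochastic block model with no edges inside communities. For block models, Decelle et al. (2011) conjectured that the KS threshold is the computational threshold for weak recovery. Its achievability was proved by Massoulié (2014), Mossel et al. (2018), Bordenave et al. (2018), and Abbe and Sandon (2018); see also Hopkins and Steurer (2017). Mossel et al. (2016) introduced the use of belief propagation (BP) to improve a weak estimate, and Chin and Sly (2021) extended it to many communities at large signal-to-noise ratio. The closest result on trees is that of Gu and Polyanskiy (2023). For colorings, it shows that BP reaches its best fixed point from any nontrivial symmetric initialization when $d>(1+C\log k/k)(k-1)^2$. Their algorithm on graphs additionally assumes an initial estimator with a well-conditioned confusion matrix. None of these works produces a proper coloring.

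**Table 1.** Guarantees for planted $k$-coloring with fixed $k$.

| References | Conditions | Outputs |
|---|---|---|
| Blum and Spencer (1995) | $d\ge n^{\varepsilon}$ | Proper coloring |
| Alon and Kahale (1997) | $d$ at least a large constant | Proper coloring |
| Abbe and Sandon (2018) | $d>(k-1)^2$ | Correlated partition |
| **Ours**, $3\le k\le20$ | $d\ge20(k-1)$ | Proper coloring, exact count, uniform sample |
| **Ours**, $k\ge21$ | $d>(k-1)^2$ | Proper coloring, exact count, uniform sample |

### 1.2 Our Contribution

We give a polynomial-time algorithm that solves planted coloring for every fixed $d>(k-1)^2$ when $k\ge21$. It has three stages. The first computes weak hints about the colors, the second amplifies them by BP, and the third rounds the result to a description of all proper colorings.

The main difficulty is in the second stage. Just above the KS threshold, the linearization of BP increases information by a factor arbitrarily close to one, so the nonlinear terms could stop the growth early. We rule this out by testing the posterior against a product over the children of a vertex. The mean and variance of this product are explicit, and its third-moment term can be bounded in terms of the information itself. This gives a closed inequality in one variable that loses nothing to first order and remains effective until the accuracy reaches $80\%$.

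Several components are adapted from earlier work. The first stage uses self-avoiding walks and color coding as in Hopkins and Steurer (2017), and the martingale of Kesten and Stigum (1966). We measure information as in Sly (2011). Exponential moments of BP on Poisson trees were used for a single hidden community by Hajek et al. (2018). The third stage follows the uncoloring and search scheme of Alon and Kahale (1997), with a short analysis that gives explicit constants.

Section 2 presents the algorithm and the main results. Section 3 proves the main theorem from a sequence of lemmas, whose proofs are in the supplementary material. Section 4 concludes.

*Notation.* We write $[n]=\{1,\dots,n\}$, and $\|\cdot\|$ is the Euclidean norm. Logarithms are natural. The parameters $k$ and $d$ are fixed as $n\to\infty$, and "w.h.p." means with probability $1-o(1)$. The letter $C$ denotes constants that depend only on $k$ and $d$. For $a\in[k]$, let $\mathbf b_a=\mathbf e_a-\mathbf 1/k\in\mathbb R^k$. We write $B_T(v)$ for the ball of radius $T$ around $v$, and $G-v$ for the graph with $v$ deleted.

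## 2 Preliminaries and Main Results

We begin with the model. Throughout the paper, let
$$m=k-1,\qquad D=\frac dm,\qquad \gamma=\frac Dm=\frac{d}{(k-1)^2},\qquad \eta=De^{-0.99D}.$$

**Definition 1 (Planted coloring model).** Let $\sigma(1),\dots,\sigma(n)$ be independent and uniform on $[k]$, and let $V_a=\sigma^{-1}(a)$. Given $\sigma$, each pair $\{u,v\}$ with $\sigma(u)\ne\sigma(v)$ is an edge of $G$ independently with probability $p=kD/n$. There are no other edges. We denote the adjacency matrix of $G$ by $A$.

A vertex thus has about $D$ neighbors of each other color on average, and the average degree is about $d$. Our standing assumption is
$$k\ge3,\qquad d>(k-1)^2,\qquad d\ge20(k-1).\tag{1}$$
Equivalently, $m\ge2$, $D>m$, and $D\ge20$. For $k\ge21$, the last condition follows from the second.

**Definition 2.** A *partial coloring* is a map $\chi$ from a set of *colored* vertices to $[k]$. It is *supported* if every colored vertex $v$ has at least four colored neighbors of each color other than $\chi(v)$. A *relabeling* of a coloring is its composition with a permutation of $[k]$.

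The first ingredient of the algorithm is a hint for each directed edge. Set
$$L=\lceil\log n/\log\gamma\rceil,\qquad M=\lceil\log\log n\rceil,\qquad X_{uv}=\frac{d/n-A_{uv}}{D}.$$
For distinct $v,w$ and any $u$, define
$$Z^v_{wu}=\sum_{P}\ \prod_{\{x,y\}\in P}X_{xy},$$
where $P$ ranges over the self-avoiding paths of length $L$ from $w$ to $u$ in the complete graph on $[n]\setminus\{v\}$. An empty sum is zero. Given vertices $u_1,\dots,u_M$ and guesses $c_1,\dots,c_M$ for their colors, let
$$Y_{w\to v}=\frac nM\sum_{i=1}^M Z^v_{wu_i}\,\mathbf b_{c_i}.\tag{2}$$
A vector $y$ whose coordinates sum to zero is converted into a probability vector by the Lipschitz map
$$\Gamma(y)=\frac1k\left(\mathbf 1+\frac{y}{\max\{K,\|y\|_\infty\}}\right),\qquad K=\frac{2\gamma}{\gamma-1}.$$
To *draw from $\Gamma(y)$ using $U\in[0,1]$* means to return the smallest $c$ with $U\le\Gamma_1(y)+\dots+\Gamma_c(y)$.

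The second ingredient is a depth $T$ and a rule $\Phi$. The rule takes a rooted tree whose vertices at depth $T$ carry hints, and returns the most likely color of the root, as computed by BP. Both are specified in Section 3.2. They depend only on $k$ and $d$, and $\Phi$ is a table of constant size.

The third ingredient is the rounding in Steps 3(c)–(e) below.

> **Algorithm 1.** Input: the graph $G$.
>
> 1. Draw independent uniform vertices $u_1,\dots,u_M$ and independent uniform variables $U_{w\to v}\in[0,1]$.
> 2. Compute all $Z^v_{wu}$ to within $n^{-2}$.
> 3. For each $(c_1,\dots,c_M)\in[k]^M$:
>    - (a) Compute $\widehat Y_{w\to v}$ from (2) with the approximate values. For each directed edge, draw a hint $h_{w\to v}$ from $\Gamma(\widehat Y_{w\to v})$ using $U_{w\to v}$.
>    - (b) For each vertex $r$ such that $B_T(r)$ induces a tree, give each vertex $w$ at depth $T$ the hint $h_{w\to v}$, where $v$ is its parent, and let $\tau(r)$ be the output of $\Phi$. For all other $r$, let $\tau(r)=1$.
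>    - (c) Start from $\tau$. While some colored vertex has at most three colored neighbors of some color other than its own, uncolor it. Call the result $\chi_0$.
>    - (d) While some uncolored vertex has exactly one color absent from its colored neighbors, give it that color. Call the result $\chi$.
>    - (e) If $\chi_0$ is nonempty and every component of the uncolored subgraph has at most $\log n$ vertices, test by exhaustive search whether $\chi$ extends to a proper coloring. If it does, return $\chi$.
> 4. Report failure.

Our main result is the following.

**Theorem 1.** *Suppose that $k$ and $d$ satisfy (1), and let $G$ be drawn as in Definition 1. Algorithm 1 runs in polynomial time. With high probability, it returns a partial coloring $\chi$ that uses all $k$ colors and has the following properties:*

*(i) $\chi$ extends to a proper $k$-coloring of $G$;*

*(ii) every proper $k$-coloring of $G$ has a relabeling that extends $\chi$;*

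*(iii) every component of the uncolored subgraph has at most $\log n$ vertices.*

Two remarks are in order. First, the threshold cannot be improved for $k\ge21$ unless the KS conjecture for detection fails. By the first moment method, the Erdős–Rényi graph $G(n,d/n)$ is w.h.p. not $k$-colorable when $d>(2k-1)\log k$. For $(2k-1)\log k<d<(k-1)^2$, a coloring algorithm would therefore distinguish the planted model from $G(n,d/n)$. This task is conjectured to be hard (Decelle et al., 2011), with low-degree evidence given by Hopkins and Steurer (2017) and Bandeira et al. (2021). We do not prove hardness, and Theorem 1 does not rely on it.

Second, we measure time in arithmetic operations. The exponent depends on $k$ and $d$, and it grows as $\gamma\downarrow1$. This growth comes from Step 2, which we implement by color coding (Alon et al., 1995).

**Proposition 1.** *There is a randomized polynomial-time procedure that w.h.p. computes all $Z^v_{wu}$ to within $n^{-2}$.*

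Since the uncolored components are small, Theorem 1 also solves the counting and sampling problems.

**Corollary 1.** *Under (1), there is a polynomial-time algorithm that, w.h.p., finds a proper $k$-coloring of $G$, computes the exact number of proper $k$-colorings, and constructs an exact sampler for the uniform distribution on them. In particular, this holds for all $k\ge21$ and all fixed $d>(k-1)^2$.*

## 3 Proofs of Main Results

We analyze the three stages in turn and then prove Theorem 1. Assumption (1) is in force throughout. The *correct guess* is $c_i=\sigma(u_i)$ for all $i$.

### 3.1 Analysis of the Hints

Our aim here is to show that, for the correct guess, $Y_{w\to v}$ is close to a local statistic with a symmetric law. For a fixed integer $R$, define
$$W^R_{w\to v}=(-D)^{-R}\sum_P\mathbf b_{\sigma(\mathrm{end}(P))},$$
where $P$ ranges over the self-avoiding paths of length $R$ from $w$ in the graph $G-v$.

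**Lemma 1.** *Let $Y_{w\to v}$ be given by (2) with the correct guess. For fixed $R$ and distinct $v,w$,*
$$\mathbb E\|Y_{w\to v}-W^R_{w\to v}\|^2\le C\gamma^{-R}+o(1).$$

Locally, $(G,\sigma)$ looks like the *colored Poisson tree*. Its root has a uniform color, and each vertex independently has $\mathrm{Poisson}(D)$ children of each color other than its own. On this tree, let $W^R=(-D)^{-R}\sum_u\mathbf b_{\sigma(u)}$, where the sum is over the vertices at depth $R$.

**Lemma 2.** *The sequence $W^R$ converges in $L^2$ to a limit $W$, and $\mathbb E\|W-W^R\|^2\le C\gamma^{-R}$. There is a constant $\alpha>1/k$ such that, given the color of the root, a draw from $\Gamma(W)$ equals that color with probability $\alpha$ and equals each other color with probability $(1-\alpha)/m$.*

### 3.2 Analysis of Belief Propagation

Consider the following experiment on the colored Poisson tree. We observe the shape of the tree up to depth $t$, together with a hint at each vertex of depth $t$. Given the colors, the hints are independent and distributed as in Lemma 2. Let $\pi^t$ be the posterior distribution of the color of the root. Its law is invariant under permutations of the coordinates. Define
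$$x_t=\frac1m\,\mathbb E(k\pi^t_1-1)^2,\qquad \varepsilon_t=1-\mathbb E\max_c\pi^t_c.$$
Here $x_t\in[0,1]$ measures information, and $\varepsilon_t$ is the smallest achievable error probability. We have $x_0=((k\alpha-1)/m)^2>0$.

The next lemma is the key estimate. Let $\kappa=k/m$ and $\psi(z)=(e^z-1)/z$.

**Lemma 3.** *Suppose that $x=x_t>0$. Then $x_{t+1}>0$, and for every $\theta>0$,*
$$x\left(\frac1{x_{t+1}}-1\right)\le\frac{\psi\big(\theta^2/(\kappa Dx)\big)}{\psi(\theta)^2}\cdot\frac{m+(e^{2\theta}-1)(1-x/\kappa)}{D}.\tag{3}$$

The information increases whenever the right-hand side is smaller than $1-x$. Choosing $\theta=\min\{10x,2\}$ achieves this on all of $(0,0.8]$.

**Lemma 4.** *There exists $t$ with $x_t>0.8$.*

From this point on, a simple rule is enough: each vertex takes the color that is least frequent among the estimates of its children.

**Lemma 5.** *If $x_t>0.8$, then $\varepsilon_{t+4}\le\eta$.*

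Fix $T$ with $\varepsilon_T\le\eta$. Let $\Phi$ return a color of maximum posterior probability when the observed tree has at most $N$ vertices, and return color $1$ otherwise. We choose the constant $N$ so that $\Phi$ errs with probability at most $1.5\eta$. Combining this with Section 3.1 gives the following guarantee on the graph.

**Proposition 2.** *For the correct guess, w.h.p. the coloring $\tau$ of Step 3(b) differs from $\sigma$ on at most $2\eta n$ vertices.*

### 3.3 Analysis of the Rounding

The errors in $\tau$ depend on $G$. We therefore use properties of $G$ that hold for all colorings simultaneously. The first says that a supported partial coloring cannot be changed slightly.

**Lemma 6.** *With high probability, the following holds for every supported partial coloring $\chi_0$ and every proper coloring $\tau'$. If they disagree on at most $14\eta n$ colored vertices, then $\tau'$ extends $\chi_0$.*

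The second says that all proper colorings are close to the planted one.

**Lemma 7.** *With high probability, every proper $k$-coloring of $G$ is within Hamming distance $7\eta n$ of a relabeling of $\sigma$.*

The third controls the uncolored vertices. For $S\subseteq[n]$, call $v\in S$ *deficient in $S$* if there is a color $c\ne\sigma(v)$ such that $v$ has at most three neighbors in $V_c\setminus S$. Let $s_*=\lfloor n/(kD)\rfloor$.

**Lemma 8.** *We have $2\eta n<s_*$ for large $n$. With high probability:*

*(a) no set $S$ of size $s_*$ has at least $s_*-2\eta n$ vertices that are deficient in $S$;*

*(b) no connected set $S$ with $\log n<|S|\le s_*$ has all of its vertices deficient in $S$.*

### 3.4 Proof of Theorem 1

Step 2 takes polynomial time by Proposition 1. There are $k^M=(\log n)^{O(1)}$ guesses, and Step 3(e) examines at most $k^{\log n}=n^{\log k}$ assignments per component. Hence the running time is polynomial. Now assume the conclusions of Proposition 2 and Lemmas 6–8, which hold together w.h.p.

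We first show that the algorithm does not fail. Consider the correct guess, and let $B=\{v:\tau(v)\ne\sigma(v)\}$, so that $|B|\le2\eta n$. During Step 3(c), let $S$ be the union of $B$ and the set of vertices uncolored so far. This set grows by at most one vertex at a time.

Every $v\in S\setminus B$ is deficient in $S$. Indeed, when $v$ was uncolored, it had at most three colored neighbors of some color $c\ne\tau(v)=\sigma(v)$. All vertices of $V_c\setminus S$ had color $c$ at that time. By Lemma 8(a), the size of $S$ never reaches $s_*$. Thus $\chi_0$ leaves fewer than $s_*$ vertices uncolored.

By construction, $\chi_0$ is supported, and it disagrees with $\sigma$ only on $B$. Lemma 6 shows that $\sigma$ extends $\chi_0$. Every assignment in Step 3(d) is forced, so $\sigma$ also extends $\chi$. When that step ends, each uncolored vertex $v$ has a color $c\ne\sigma(v)$ that is absent from its colored neighbors. Consequently, if $S'$ is a component of the uncolored subgraph, every vertex of $S'$ is deficient in $S'$. Lemma 8(b) gives $|S'|\le\log n$. The test in Step 3(e) therefore succeeds for the correct guess.

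It remains to verify the claims for the returned $\chi$, which may come from a different guess. Properties (i) and (iii) are checked in Step 3(e). Since $\chi_0$ is nonempty and supported, it uses all $k$ colors. Let $\tau_1$ be a proper extension of $\chi$, and let $\tau_2$ be any proper coloring. By Lemma 7, some relabeling $\tau_2'$ of $\tau_2$ is within distance $14\eta n$ of $\tau_1$. By Lemma 6, $\tau_2'$ extends $\chi_0$. Since the assignments in Step 3(d) are forced, it extends $\chi$. This proves (ii). ∎

## 4 Concluding Remarks

We showed that planted $k$-coloring is solvable in polynomial time at every fixed average degree above the Kesten–Stigum threshold when $k\ge21$, and that its solutions can be counted and sampled exactly. For $3\le k\le20$, our condition $d\ge20(k-1)$ does not reach the predicted threshold, apart from the boundary value $D=20$ being shared with $k=21$. Closing this gap is the main remaining problem. Sharper numerical estimates should lower the number $21$. The case $k=3$ seems to need a different rounding method, because the planted coloring is not expected to have frozen vertices just above $d=4$. Another direction is to replace the path sums by a nearly linear-time initialization.

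---

# Supplementary Material

## A Proofs in Section 2

### A.1 Proof of Proposition 1

Let $S_{wu}$ be the sum of $\prod_{e\in P}|X_e|$ over all self-avoiding paths of length $L$ from $w$ to $u$. Given $\sigma$, the variables $X_e$ are independent and satisfy $\mathbb E[|X_e|\mid\sigma]\le2k/n$. Hence $\sum_{w,u}\mathbb ES_{wu}\le n(2k)^L$. By Markov's inequality, w.h.p. all $S_{wu}$ are at most $n^2(2k)^L=n^{O(1)}$.

Give the vertices independent uniform labels in $[L+1]$. A path of length $L$ has distinct labels with probability $q_L=(L+1)!/(L+1)^{L+1}\ge e^{-L-1}$. The part of $Z^v_{wu}$ coming from such paths can be computed in time $2^Ln^{O(1)}$, by dynamic programming over the current endpoint and the set of labels used. Dividing by $q_L$ gives an unbiased estimator of $Z^v_{wu}$ of absolute value at most $e^{L+1}S_{wu}=n^{O(1)}$. By Hoeffding's inequality and the union bound, averaging over polynomially many independent labelings gives accuracy $n^{-2}$ for all triples w.h.p. ∎

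### A.2 Proof of Corollary 1

Since $\chi$ uses every color, its $k!$ relabelings have disjoint sets of extensions. By Theorem 1, the proper extensions of these relabelings are exactly the proper colorings of $G$. A proper extension of $\chi$ consists of one valid assignment for each uncolored component, and these assignments can be listed in polynomial time. The number of proper colorings is $k!$ times the product of the lengths of the lists. To sample, choose a uniform entry from each list and apply a uniform relabeling. ∎

## B Proofs in Section 3.1

### B.1 Proof of Lemma 1

Fix $v$ and $w$. All paths below are self-avoiding, start at $w$, and lie in the complete graph on $[n]\setminus\{v\}$. Let $\bar X_e=-A_e/D$. Then
$$W^R_{w\to v}=\sum_{|P|=R}\ \prod_{e\in P}\bar X_e\,\mathbf b_{\sigma(\mathrm{end}(P))}.$$
Write $\bar W$ for this vector, and define
$$\widetilde W=\sum_{|P|=L}\ \prod_{e\in P}X_e\,\mathbf b_{\sigma(\mathrm{end}(P))}=\sum_uZ^v_{wu}\mathbf b_{\sigma(u)}.$$
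We will prove that
$$\sum_u\mathbb E(Z^v_{wu})^2\le\frac Cn,\qquad \mathbb E\|\widetilde W-\bar W\|^2\le\sum_{s>R}\gamma^{-s}+o(1).\tag{4}$$
Given $(G,\sigma)$, the vector $Y_{w\to v}$ is an average of $M$ independent terms with mean $\widetilde W$. Thus the first bound gives
$$\mathbb E\|Y_{w\to v}-\widetilde W\|^2\le\frac nM\sum_u\mathbb E(Z^v_{wu})^2\le\frac CM=o(1),$$
and the lemma follows from the second. Each quantity in (4) expands into sums over pairs of paths $(P,Q)$, which we now estimate.

*Edge kernels.* Let $\Lambda(a,b)=k\mathbf 1\{a=b\}-1$. For an edge with endpoint colors $a,b$, we have $\mathbb E[A_e\mid\sigma]=(d/n)(1-\Lambda/m)$. Therefore
$$n\,\mathbb E[X_e\mid\sigma]=\Lambda,\qquad n\,\mathbb E[\bar X_e\mid\sigma]=\Lambda-m.$$
For an edge used by both paths, $\gamma n$ times the conditional mean of $X_e^2$, $X_e\bar X_e$, or $\bar X_e^2$ equals, respectively,
$$(1-\Lambda/m)(1-2d/n)+d/n,\qquad(1-\Lambda/m)(1-d/n),\qquad1-\Lambda/m.$$
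For large $n$, these three *shared kernels* take values in $[0,2]$. Each has constant row average, equal to $1-d/n$ or $1$.

Averaging over the color of a vertex of degree two composes kernels by the rule $(J\circ J')(a,b)=k^{-1}\sum_cJ(a,c)J'(c,b)$. The $\ell$-fold composition of $\Lambda$ is $\Lambda$, and that of $\Lambda-m$ is $\Lambda+(-m)^\ell$. Compositions of a shared kernel stay in $[0,2]$. Finally, both $\Lambda$ and $\Lambda-m$ fix the function $a\mapsto\mathbf b_a$, because it has mean zero.

*Shapes.* Cut $Q$ at each visit to a vertex of $P$. Every piece is either an edge of $P$ or an *excursion*, meaning a subpath with no edge and no interior vertex on $P$. All excursions except possibly the last end on $P$. Let $r$ be the number that do, and let $s$ be the number of shared edges. If $P\cup Q$ has $E$ edges, then it has $E-r$ vertices other than $w$.

The *shape* of $(P,Q)$ is the pair up to renaming these vertices. For given path lengths, it is determined by the following data:

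- the starting time, ending time, and landing position of each of the $r$ excursions that end on $P$;
- the starting time of the remaining excursion, if there is one;
- the direction of each of the at most $r+1$ runs of $Q$ along $P$.

Hence there are at most $(2(L+1)^3)^{r+1}$ shapes with a given $r$.

Mark $w$, the other endpoints of $P$ and $Q$, and the endpoints of the excursions. The marks cut $P\cup Q$ into at most $3r+4$ chains. The interior vertices of each chain have degree two, and all its edges have the same kernel. After averaging over interior colors, each chain contributes a kernel bounded by a constant $C'$. We can take $C'=2m^R$ in general, and $C'=m$ when only the variables $X_e$ occur. A shape has at most $n^{E-r}$ realizations, so its total contribution has absolute value at most
$$n^{E-r}\cdot n^{-E}\gamma^{-s}(C')^{3r+4}=n^{-r}\gamma^{-s}(C')^{3r+4}.\tag{5}$$
Since $L=O(\log n)$, the shapes with $r\ge1$ contribute $O(L^6/n)$ in total, and those with $r\ge2$ contribute $O(L^9/n^2)$.

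*The first bound in (4).* Here $P$ and $Q$ have length $L$ and the same endpoint. If $r=0$, then $P=Q$, and the contribution is at most $\gamma^{-L}\le1/n$. If $r=1$, then $Q$ follows the first $s_1$ edges of $P$, makes one excursion, and follows the last $s_2$ edges of $P$. The pair $(s_1,s_2)$ determines the shape, so (5) bounds the contribution by $Cn^{-1}\sum_{s_1,s_2\ge0}\gamma^{-s_1-s_2}=O(1/n)$. The remaining shapes contribute $o(1/n)$.

*The second bound in (4).* Let $P$ and $Q$ have lengths $i,j\in\{R,L\}$. The shapes with $r\ge1$ contribute $o(1)$. If $r=0$, the paths share their first $s\le\min\{i,j\}$ edges and are otherwise disjoint. Averaging over the two branches replaces both endpoint vectors by the vector $\mathbf b_a$ of the branching vertex, and $\|\mathbf b_a\|^2=m/k$. Averaging over the shared part gives a factor $1-O(L/n)$. The shape has $(1-O(L^2/n))n^E$ realizations, so it contributes $(1+O(L^2/n))(m/k)\gamma^{-s}$.

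With $\Sigma_i=(m/k)\sum_{s=0}^i\gamma^{-s}$, we conclude that
$$\mathbb E\|\widetilde W\|^2=\Sigma_L+o(1),\qquad\mathbb E\langle\widetilde W,\bar W\rangle=\Sigma_R+o(1),\qquad\mathbb E\|\bar W\|^2=\Sigma_R+o(1).$$
Thus $\mathbb E\|\widetilde W-\bar W\|^2=\Sigma_L-\Sigma_R+o(1)$, which completes the proof. ∎

### B.2 Proof of Lemma 2

For a vertex of color $a$, the sum of the vectors $\mathbf b_{\sigma(u)}$ over its children has mean $D\sum_{c\ne a}\mathbf b_c=-D\mathbf b_a$. The trace of its covariance is $dm/k$. Hence $W^R$ is a martingale, and
$$\mathbb E\|W^{R+1}-W^R\|^2=D^{-2(R+1)}d^{R+1}\frac mk=\frac mk\gamma^{-(R+1)}.$$
This proves convergence at the stated rate. It also gives $\mathbb E\|W\|^2=(m/k)K/2$.

Let $a$ be the color of the root. The martingale property gives $\mathbb EW_a=m/k$. Therefore
$$\mathbb E\frac{KW_a}{\max\{K,\|W\|_\infty\}}\ge\frac mk-\mathbb E\big[\|W\|\mathbf 1\{\|W\|>K\}\big]\ge\frac mk-\frac{\mathbb E\|W\|^2}{K}=\frac m{2k}.$$
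So $\alpha=\mathbb E\Gamma_a(W)>1/k$. The tree and the map $\Gamma$ are equivariant under permutations of the colors, which gives the remaining claims. ∎

## C Proofs in Section 3.2

### C.1 Proof of Lemma 3

Let $\mu$ be the law of $\xi=k\pi^t-\mathbf 1$. Its coordinates are exchangeable, lie in $[-1,m]$, and sum to zero. Hence
$$\mathbb E\xi_1=0,\qquad\mathbb E\xi_1^2=mx,\qquad\mathbb E\xi_1\xi_a=-x\quad(a\ne1).$$
Since $1+\xi_1\ge0$, the Cauchy–Schwarz inequality gives
$$(\mathbb E[\xi_1(1+\xi_1)])^2\le\mathbb E[1+\xi_1]\;\mathbb E[\xi_1^2(1+\xi_1)].$$
Equivalently,
$$\mathbb E\xi_1^3\ge m^2x^2-mx.\tag{6}$$

In the experiment of depth $t+1$, each child $j$ of the root has a vector $\xi^j$ computed from its own subtree. By Bayes' rule, the law of this vector given that the child has color $c$ is $(1+\xi_c)\mu(d\xi)$. Given that the root has color $a$, the vectors $\xi^j$ therefore form a Poisson process with intensity
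$$D\sum_{c\ne a}(1+\xi_c)\,\mu(d\xi)=D(m-\xi_a)\,\mu(d\xi).$$
Write $\mathbb E_a$ and $\mathrm{Var}_a$ for the conditional mean and variance. For bounded $f$,
$$\mathbb E_a\prod_j(1+f(\xi^j))=\exp\big(D\,\mathbb E[(m-\xi_a)f(\xi)]\big).\tag{7}$$

Set $y=\kappa Dx$ and $s=\theta/y$, and consider the statistic
$$g=\prod_j\left(1-\frac sm\,\xi^j_1\right).$$
By (7), $\mathbb E_1g=g_1:=e^{sDx}$, and $\mathbb E_ag=g_2:=e^{-sDx/m}$ for $a\ne1$. In particular, $g_1/g_2=e^\theta$. Applying (7) to $g^2$ gives
$$\mathrm{Var}_a\,g=(\mathbb E_ag)^2\big(e^{s^2v_a}-1\big),\qquad v_a=\frac D{m^2}\mathbb E[(m-\xi_a)\xi_1^2].$$
Using $0\le m-\xi_a\le k$, then $\sum_a\xi_a=0$, and then (6), we obtain
$$0\le v_a\le y,\qquad\sum_av_a=my,\qquad v_1\le Dx-Dx^2+\frac{Dx}m=y\left(1-\frac x\kappa\right).$$
By convexity, $e^{s^2v_a}-1\le(v_a/y)(e^{\theta^2/y}-1)$. It follows that
$$\sum_a\mathrm{Var}_a\,g\le g_2^2\,\big(e^{\theta^2/y}-1\big)\big[m+(e^{2\theta}-1)(1-x/\kappa)\big].\tag{8}$$

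Let $I$ be the indicator that the root has color $1$. Then $\mathrm{Var}\,I=m/k^2$ and $x_{t+1}=\mathrm{Var}(\pi^{t+1}_1)/\mathrm{Var}\,I$. Since $g$ is a function of the observation,
$$\mathrm{Cov}(g,\pi^{t+1}_1)=\mathrm{Cov}(g,I)=\frac m{k^2}(g_1-g_2).$$
The Cauchy–Schwarz inequality and the law of total variance now yield
$$x_{t+1}\ge\frac{(m/k^2)(g_1-g_2)^2}{(m/k^2)(g_1-g_2)^2+k^{-1}\sum_a\mathrm{Var}_a\,g}>0.$$
Thus $1/x_{t+1}-1\le\kappa\sum_a\mathrm{Var}_a\,g/(g_1-g_2)^2$. Substitute (8), multiply by $x$, and use $\kappa x=y/D$ to obtain (3). ∎

### C.2 Proof of Lemma 4

We first remove the dependence of (3) on $k$ and $D$. Let $0<\theta\le2$ and $z=x(e^{2\theta}-1)$, so that $z<54$. We claim that
$$m+\frac zk\le D+\frac z{21}.$$
This is clear for $k\ge21$. For $3\le k\le20$, it follows from
$$\frac zk-\frac z{21}=\frac{z(21-k)}{21k}\le21-k\le D-m.$$
Now use $1-x/\kappa=1-x+x/k$, the bound $D\ge20$, and the monotonicity of $\psi$. The right-hand side of (3) is at most
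$$F(x,\theta)=\frac{\psi(\theta^2/(20x))}{\psi(\theta)^2}\left[1+\frac{e^{2\theta}-1}{20}\left(1-\frac{20x}{21}\right)\right].$$
Let $F(x)=F(x,\min\{10x,2\})$, which is continuous on $(0,0.8]$. We show that $x+F(x)<1$ on this interval.

*Case $0<x\le0.2$.* Here $\theta=10x$ and $\theta^2/(20x)=\theta/2$. Since $\psi(\theta/2)/\psi(\theta)=2/(e^{\theta/2}+1)\le1/(1+\theta/4)$,
$$F(x)\le\frac1{1+\theta/4}\left[\frac\theta{e^\theta-1}+\frac{\theta(e^\theta+1)}{20}\right].$$
The bracket is convex in $\theta$, because $\theta/(e^\theta-1)=(\theta/2)\coth(\theta/2)-\theta/2$ is convex. It tends to $1$ at $\theta=0$, and it is less than $0.314+0.839<1.16$ at $\theta=2$. Hence it is at most $1+0.08\theta$ on $(0,2]$. On the same interval,
$$(1+\theta/4)(1-\theta/10)=1+0.15\theta-0.025\theta^2\ge1+0.1\theta.$$
Thus $F(x)<1-\theta/10=1-x$.

*Case $0.2\le x\le0.8$.* Here $\theta=2$. We have $\psi(2)^{-2}<0.098$, and the bracket in $F(x,2)$ is at most $3.68-2.55x$. By convexity, $\psi(z)\le1+0.72z$ on $(0,1]$. Therefore
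$$x+F(x)\le x+0.098\left(1+\frac{0.144}x\right)(3.68-2.55x).$$
The right-hand side is an affine function plus a positive multiple of $1/x$, so it is convex. It is less than $0.74$ at $x=0.2$ and less than $0.99$ at $x=0.8$. This proves the claim.

By Lemma 3, $x_{t+1}\ge x_t/(x_t+F(x_t))$ whenever $0<x_t\le0.8$. If $x_0\le0.8$, then $x+F(x)$ is bounded away from $1$ on the compact interval $[x_0,0.8]$. Hence $x_t$ grows geometrically until it exceeds $0.8$. ∎

### C.3 Proof of Lemma 5

Since $\max_c\pi_c\ge\sum_c\pi_c^2$, we have $\varepsilon_t\le1-(1+mx_t)/k\le0.2$.

Suppose that $\varepsilon=\varepsilon_j\le0.2$ for some $j$. In the experiment of depth $j+1$, estimate the color of each child by maximizing its posterior, with ties broken uniformly at random. By symmetry, each wrong color is returned with probability $\varepsilon/m$. Let $N_c$ be the number of children with estimate $c$. Given that the root has color $a$, these counts are independent Poisson variables. The mean of $N_a$ is $D\varepsilon$, and the mean of $N_c$ is $D(1-\varepsilon/m)$ for $c\ne a$. The Chernoff bound gives
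$$\mathbb P(N_c\le N_a)\le\inf_{0<z\le1}\mathbb Ez^{N_c-N_a}=\exp\Big(-D\big(\sqrt{1-\varepsilon/m}-\sqrt\varepsilon\big)^2\Big).$$
Estimate the root by a least frequent color. Since $2\le m\le D$, the union bound yields
$$\varepsilon_{j+1}\le De^{-Dq(\varepsilon_j)},\qquad q(\varepsilon)=\big(\sqrt{1-\varepsilon/2}-\sqrt\varepsilon\big)^2.$$
The function $q$ is decreasing on $[0,0.2]$. For $c\ge1/4$, the function $De^{-cD}$ is decreasing on $D\ge20$. Four applications give the following bounds.

| Upper bound on $\varepsilon_j$ | Lower bound on $q(\varepsilon_j)$ | Upper bound on $\varepsilon_{j+1}$ |
|---|---|---|
| $0.2$ | $0.25$ | $20e^{-5}<0.14$ |
| $0.14$ | $0.34$ | $20e^{-6.8}<0.025$ |
| $0.025$ | $0.69$ | $20e^{-13.8}<2.1\times10^{-5}$ |
| $2.1\times10^{-5}$ | $0.99$ | $De^{-0.99D}=\eta$ |

This completes the proof. ∎

### C.4 Proof of Proposition 2

Fix $R$. Draw $h^R_{w\to v}$ from $\Gamma(W^R_{w\to v})$ using the same variable $U_{w\to v}$ as the algorithm. Let $\tau^R$ be the result of Step 3(b) with these hints. The constants $C$ below do not depend on $R$.

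We first compare $\tau$ with $\tau^R$. Since $\Gamma$ is Lipschitz, draws from $\Gamma(y)$ and $\Gamma(y')$ using the same uniform variable differ with probability at most $C\|y-y'\|$. Let $\mathcal E$ be the event that Step 2 is accurate. It holds w.h.p. and implies $\|\widehat Y_{w\to v}-Y_{w\to v}\|\le1/n$. Let $J$ be the number of directed edges with $h_{w\to v}\ne h^R_{w\to v}$.

Given $\sigma$ and $u_1,\dots,u_M$, the variable $A_{wv}$ has mean at most $p$. It is independent of $Y_{w\to v}$ and $W^R_{w\to v}$, which involve only edges of $G-v$. Lemma 1 therefore gives
$$\mathbb E[J\mathbf 1_{\mathcal E}]\le Cp\sum_{w\ne v}\big(\mathbb E\|Y_{w\to v}-W^R_{w\to v}\|+1/n\big)\le Cn\big(\gamma^{-R/2}+o(1)\big).$$
If $\tau(r)\ne\tau^R(r)$, then $r\in B_T(w)$ for one of these edges $w\to v$. By the Cauchy–Schwarz inequality, the number of such $r$ is at most $(J\sum_w|B_T(w)|^2)^{1/2}$. Comparison with a branching process with $\mathrm{Binomial}(n,p)$ offspring gives $\mathbb E|B_T(w)|^2\le C$. Hence
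$$\mathbb E\big[|\{r:\tau(r)\ne\tau^R(r)\}|\,\mathbf 1_{\mathcal E}\big]\le Cn\big(\gamma^{-R/4}+o(1)\big).\tag{9}$$

Next we analyze $\tau^R$. The event $\tau^R(r)\ne\sigma(r)$ is determined by $B_{T+R}(r)$, its colors, and its independent marks $U_{w\to v}$. We use the standard local convergence of this model (van der Hofstad, 2024, Chapter 3): the colored balls of fixed radius around two fixed vertices can be coupled w.h.p. with those of two independent colored Poisson trees. By Chebyshev's inequality, the fraction of vertices with $\tau^R(r)\ne\sigma(r)$ converges in probability to the corresponding probability on the tree.

On the tree, the hint at a vertex of depth $T$ is drawn from $\Gamma(W^R)$, with $W^R$ computed in the subtree of that vertex. Replace each $W^R$ by its limit $W$. By Lemma 2, this changes some hint with probability at most $Cd^T\gamma^{-R/2}$. The new hints are conditionally independent given the colored tree up to depth $T$, and they have the law used in Section 3.2. So the limiting error fraction of $\tau^R$ is at most $1.5\eta+C\gamma^{-R/2}$.

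For large $R$, this fraction is below $1.75\eta$. By (9) and Markov's inequality,
$$\limsup_{n\to\infty}\mathbb P\big(|\{r:\tau(r)\ne\sigma(r)\}|>2\eta n\big)\le C\gamma^{-R/4}.$$
The left-hand side does not depend on $R$, so it is zero. ∎

## D Proofs in Section 3.3

Throughout this section, we condition on a coloring $\sigma$ with $\big||V_a|-n/k\big|\le n^{2/3}$ for all $a$, which holds w.h.p. To check the numerical inequalities, we use $m\le D$ and $k\le D+1$. Each resulting function of $D$ is decreasing on $[20,\infty)$. It therefore suffices to evaluate it at $D=20$, where $D(D+1)=420$ and $\eta<5.1\times10^{-8}$.

### D.1 Proof of Lemma 6

The expected number of sets of $s$ vertices that span at least $2s$ edges is at most
$$\binom ns\binom{\binom s2}{2s}p^{2s}\le\left(\frac{en}s\right)^s\left(\frac{esp}4\right)^{2s}=\left(\frac{e^3(kD)^2}{16}\cdot\frac sn\right)^s.$$
We have $14\eta\,e^3(kD)^2/16<0.2$. Hence the sum of these bounds over $1\le s\le14\eta n$ tends to zero. Thus w.h.p. no nonempty set of size at most $14\eta n$ induces a subgraph of minimum degree at least four.

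Let $S$ be the set of colored vertices on which $\chi_0$ and $\tau'$ disagree. Each $v\in S$ has at least four neighbors $w$ with $\chi_0(w)=\tau'(v)$. Since $\tau'$ is proper, $\tau'(w)\ne\tau'(v)$, so each such $w$ belongs to $S$. Hence $S$ is empty. ∎

### D.2 Proof of Lemma 7

We compare entropy and energy row by row, in the manner of Achlioptas and Naor (2005). For a map $\tau':[n]\to[k]$, let $\rho_{ac}$ be the fraction of $V_a$ that receives color $c$. Let $\rho_a$ be the $a$-th row of $\rho$, and set
$$s_c=\sum_a\rho_{ac},\qquad\delta_a=1-\max_c\rho_{ac}.$$
There are polynomially many possible matrices $\rho$. The number of maps with a given matrix is at most $\exp\big((n/k)\sum_aH(\rho_a)+o(n)\big)$, where $H$ is the entropy.

The number of pairs that are monochromatic under $\tau'$ but not under $\sigma$ is
$$\frac{n^2}{2k^2}\Big(\sum_cs_c^2-\sum_a\|\rho_a\|^2\Big)+o(n^2).$$
If $\tau'$ is proper, none of these pairs is an edge. Since $\sum_cs_c^2=k+\sum_c(s_c-1)^2$, the expected number of proper colorings with matrix $\rho$ is at most
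$$\exp\left(\frac nk\Big[\sum_af(\rho_a)-\frac D2\sum_c(s_c-1)^2\Big]+o(n)\right),\qquad f(\nu)=H(\nu)-\frac D2(1-\|\nu\|^2).\tag{10}$$

We claim that every probability vector $\nu$, with $\delta=1-\max_c\nu_c$, satisfies
$$f(\nu)+\delta\le e^2De^{-D}<6.1\eta.\tag{11}$$
The second inequality holds because $e^{2-0.01D}\le e^{1.8}<6.1$. For the first, the case $\delta=0$ is immediate. If $\delta\ge1/2$, then $\|\nu\|^2\le1/2$, and
$$f(\nu)+\delta\le\log k+1-D/4<0.$$
If $0<\delta<1/2$, then $H(\nu)\le\delta\log(em/\delta)$ and $1-\|\nu\|^2\ge2\delta(1-\delta)$. Hence
$$f(\nu)+\delta\le\delta\big[\log(e^2D/\delta)-D(1-\delta)\big].$$
For $\delta\ge1/D$, the bracket is at most $2+2\log D-D/2<0$. For $\delta<1/D$, the right-hand side is at most $\delta\log(e^3De^{-D}/\delta)$, whose maximum over $\delta>0$ is $e^2De^{-D}$. This proves (11).

By (10), (11), and the union bound, w.h.p. every proper coloring satisfies
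$$\sum_a\delta_a+\frac D2\sum_c(s_c-1)^2\le6.5k\eta<10^{-5}.$$
In particular, each row has an entry larger than $0.9$, and each column sum is less than $1.1$. The largest entries of the rows therefore lie in distinct columns and define a relabeling of $\sigma$. The distance from $\tau'$ to this relabeling is $\sum_a|V_a|\delta_a\le7\eta n$. ∎

### D.3 Proof of Lemma 8

The first claim follows from $2\eta kD<10^{-4}$.

Fix $S$ with $|S|\le s_*$. Whether $v\in S$ is deficient depends only on the edges from $v$ to the complement of $S$. These events are independent for different $v$, and they are independent of the edges inside $S$. For each color $c$, we have $p|V_c\setminus S|\ge D-1-o(1)$. So each event has probability at most $m\,\mathbb P(\mathrm{Poisson}(D-1)\le3)+o(1)$, uniformly in $S$. Moreover,
$$ekDm\,\mathbb P(\mathrm{Poisson}(D-1)\le3)\le eD^2(D+1)\,e^{-(D-1)}\sum_{j=0}^3\frac{(D-1)^j}{j!}<0.18.$$
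For large $n$, each event thus has probability at most $q_*=1/(5ekD)$.

For (a), we sum over $S$ and over the set of its vertices that are not deficient. The probability of failure is at most
$$\binom n{s_*}2^{s_*}q_*^{\,s_*-2\eta n}\le C\left(\frac25\right)^{s_*}(5ekD)^{2\eta n}.$$
This tends to zero because $2\eta kD\log(5ekD)<10^{-3}<\log(5/2)$.

For (b), we sum over $S$ and its spanning trees. The expected number of connected sets of size $s\le s_*$ in which every vertex is deficient is at most
$$\binom nss^{s-2}p^{s-1}q_*^{\,s}\le n(ekDq_*)^s=n5^{-s}.$$
The sum over $s>\log n$ is $O(n^{1-\log5})=o(1)$. ∎
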